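\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{introtheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mc}{\mathcal}
\newcommand{\A}{\mc A}
\newcommand{\W}{\mc W}
\newcommand{\D}{\mc D}
\newcommand{\G}{\mc G}
\newcommand{\Sc}{\mc S}
\newcommand{\bH}{\mathbf H}
\newcommand{\bU}{\mathbf U}
\newcommand{\e}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}

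\title[Completeness for time-periodic $N$-body systems]{Asymptotic completeness for $N$-body Hamiltonians with time-periodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the scattering of $N$ quantum particles in $\R^n$, $n\ge3$, whose pair potentials are periodic in time and arbitrarily large.

For Schwartz potentials we prove asymptotic completeness, with bound clusters allowed, under a non-resonance condition on the proper subsystems. We also prove completeness for an open dense set of potentials decaying faster than $|x|^{-2}$. On that set every cluster breaks up and Sobolev norms stay bounded.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper proves asymptotic completeness for any number of particles with large time-periodic interactions, in two forms. The first concerns systems that may form bound clusters. We show that a non-resonance condition on the proper subsystems implies completeness. The proof rests on a time-integrable pointwise bound for the propagator, modeled on the one that Beceanu and Goldberg \cite{BG} obtained for the wave equation. This bound is uniform in the momentum, so it can stand in for conservation of energy.

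The second form has no spectral hypothesis. Every system can be made complete by an arbitrarily small smooth change of its pair potentials, and it then stays complete under all further small changes.

\subsection{Setup}
Take $N\ge2$ particles of arbitrary masses in $\R^n$, $n\ge3$. With the center of mass removed, the configuration space is a Euclidean space $X$ of dimension $d=n(N-1)$, and the kinetic energy is $-\Delta$.

For a partition $a$ of the particles into clusters, $X_a$ is the subspace where the particles of each cluster coincide, and $X^a=X_a^\perp$. We write $\pi^a,\pi_a$ for the projections, $x=x^a+x_a$, and $\Delta=\Delta^a+\Delta_a$. Partitions are ordered by inclusion of the spaces $X^a$. The smallest is called $0$ and the largest $1$. One has $X^{a\vee b}=X^a+X^b$, and $\dim X^b-\dim X^a\ge3$ when $a<b$. A pair $\alpha$ counts as a partition, with $X^\alpha\cong\R^n$.

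Let $\T=\R/\Z$ and let $V_\alpha:\T\times\R^n\to\R$ be the pair potentials. The Hamiltonian
$$
H^a(t)=-\Delta^a+\sum_{\alpha\le a}V_\alpha(t,x^\alpha)\quad\text{on }L^2(X^a)
$$
has a unitary propagator $U^a(t,s)$ and a monodromy operator $M^a=U^a(1,0)$. Let $P_c^a$ project onto the continuous subspace of $M^a$. The index is dropped when $a=1$.

A \emph{channel} is a partition $a<1$ together with an eigenfunction $\phi$ of $M^a$. The free channel is $a=0$, $\phi=1$. The wave operators are
$$
\Omega^\pm_{a,\phi}g=\lim_{t\to\pm\infty}U(0,t)\big(U^a(t,0)\phi\otimes e^{it\Delta_a}g\big).
$$
If $\phi$ and the potentials are Schwartz, these limits exist by Cook's method. The system is \emph{asymptotically complete} if, for each sign, their ranges span the continuous subspace of $M$.

\begin{definition}\label{def:regular}
A partition $a\ne0$ is \emph{regular} if the eigenfunctions of $M^a$ span a finite-dimensional subspace of $\Sc(X^a)$ and
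$$
\sum_{l\ge0}|\la\phi,(M^a)^lP^a_c\phi\ra|^2<\infty\quad\text{for all }\phi\in\Sc(X^a).
$$
\end{definition}

This is the analogue of the usual exclusion of threshold eigenvalues and resonances. For a static pair in $\R^3$, the terms of the series are $O(l^{-3})$ when zero is neither an eigenvalue nor a resonance, while a resonance makes them comparable to $l^{-1}$ \cite{JK}.

\subsection{Summary of Results}
Our first result makes no assumption on the full system. For three particles it restricts only the two-body problems.

\begin{introtheorem}[Theorem~\ref{thm:AC}]
Let $V_\alpha\in\Sc(\T\times\R^n)$, and suppose every $a$ with $0<a<1$ is regular. Then the system is asymptotically complete.
\end{introtheorem}

Let $\nu$ be the least value of $\dim X_a$ over all channels, and let $P_c(s)=U(s,0)P_cU(0,s)$.

\begin{introtheorem}[Theorem~\ref{thm:kernel}]
If the partition $1$ is regular as well, then
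$$
|(U(t,s)P_c(s))(x,y)|\les|t-s|^{-d/2}+|t-s|^{-\nu/2}.
$$
\end{introtheorem}

In \cite{BG}, the time integral of the perturbed wave kernel is bounded by that of the free one. The proof conjugates by the free Green's function and inverts in an algebra of time-integrable operators on $L^\infty$, following \cite{Bec}. It works because $\frac{|x-y|}{|x-z||z-y|}\le\frac1{|x-z|}+\frac1{|z-y|}$.

We conjugate by the free Schr\"odinger kernel, and the same inequality reappears in the time variable as \eqref{eq:3G}. Three changes are needed. The space $L^\infty$ is replaced by a space of superpositions of defocusing chirps. Bound clusters become separate components of the wave function. Finally, Wiener's theorem is replaced by a bootstrap based on the group law.

The last result is proved by $L^2$ methods and shows, in particular, that the hypotheses above are generic. Let $C^m_\delta$ be the space of real functions on $\T\times\R^n$ whose derivatives of order at most $m$ are continuous and $o(|y|^{-\delta})$, with the weighted supremum norm.

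\begin{introtheorem}[Theorem~\ref{thm:generic}]
Let $\delta>2$ and $m\ge0$. For an open dense set of pair potentials in $C^m_\delta$, the wave operators of the free channel are unitary and $U(t,s)$ is uniformly bounded on $H^m$. For an open dense set in $\Sc(\T\times\R^n)$, moreover, every partition is regular and $|U(t,s)(x,y)|\les|t-s|^{-d/2}$.
\end{introtheorem}

We do not treat dimensions $n\le2$, slower decay, or resonant subsystems. Our perturbations differ from pair to pair, so we make no genericity claim for identical particles.

\subsection{Comparison with previous results}
For static short-range potentials, completeness is due to Sigal and Soffer \cite{SS}; see also Graf \cite{Gr}. Their proofs use conservation of energy. The weak coupling theory of Iorio and O'Carroll \cite{IO} does not need it.

For time-periodic potentials, Yajima \cite{Ya1} and Howland \cite{Ho} settled the two-body problem. Korotyaev \cite{Ko} and Nakamura \cite{Na} treated three particles under assumptions on the two-body subsystems, with rougher potentials than in Theorem~\ref{thm:AC}. M{\o}ller and Skibsted \cite{MS} developed the spectral theory for all $N$ but did not obtain completeness. See \cite{Sk} for recent work on the short-range theory and its present limits. We know of no earlier completeness theorem for general large time-periodic interactions when $N\ge4$.

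Dispersive estimates for large static potentials go back to \cite{JSS}. Small time-dependent potentials were treated by Rodnianski and Schlag \cite{RSch}, and Strichartz estimates for small $N$-body interactions by Hong \cite{Hong}.

Several ingredients are classical. Equation \eqref{eq:WVW} is that of Weinberg and van Winter \cite{We,vW}, and the treatment of bound states resembles Weinberg's quasiparticle method. Lemma~\ref{lem:fast} is a standard positive commutator. The mechanism in Section~\ref{sec:generic} is the Fermi golden rule, as in \cite{Ya2,AHS,SW}. Those works follow a given eigenvalue, whereas our estimate requires no knowledge of the unperturbed spectrum.

\subsection{Notations}
For $z=(x,\xi)\in X\times X$ let $g_z(y)=\pi^{-d/4}e^{i\xi\cdot y-|y-x|^2/2}$, so that $f=(2\pi)^{-d}\int g_z\la g_z,f\ra\,dz$. The space $\Sigma^r$ has the norm
$$
\|f\|_{r}^2=\int(1+|z|)^{2r}|\la g_z,f\ra|^2\,dz\sim\|(|x|^2-\Delta)^{r/2}f\|_{L^2}^2 .
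$$
These spaces have intersection $\Sc$ and union $\Sc'$. For $r'>d$, the embedding $\Sigma^{r+r'}\subset\Sigma^r$ is Hilbert--Schmidt and $L^\infty\subset\Sigma^{-r'}$; see \cite{Gro}. Operator families $A(t,s)$ are defined for $t\ge s$, and $(A*A')(t,s)=\int_s^tA(t,u)A'(u,s)\,du$.

\section{Pointwise bounds for coupled systems}\label{sec:main}

We first describe a class of matrix Hamiltonians. A \emph{factor of level} $c\neq0$ acts on the variable $x^c$ only. It is either multiplication by $w(t)$ or a rank one operator $|\phi(t)\ra\la\psi(t)|$ on $L^2(X^c)$, where $w,\phi,\psi\in C(\T;\Sc(X^c))$. The level of a product of factors is the join of their levels.

Fix finitely many components $j\in\mc J$, each with a partition $b_j<1$ and a real number $\lambda_j$. On $L^2(X;\C^{\mc J})$, with coordinate vectors $\e_j$, put
$$
\bH_0=\bigoplus_j(\lambda_j-\Delta_{b_j}),\qquad \nu=\min_j\dim X_{b_j}\ge3 .
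$$
A \emph{vertex of level} $c$ is a matrix whose $(j,l)$ entry is a finite sum of products of level $c$, subject to two rules.
\begin{enumerate}
\item[(V1)] The entry vanishes unless $b_j<c$ and $b_l<c$.
\item[(V2)] If $b_j\ne0$, each product begins with a rank one factor of level $\ge b_j$. If $b_l\ne0$, each product ends with a rank one factor of level $\ge b_l$.
\end{enumerate}
A \emph{system} is an operator $\bH=\bH_0+\sum_cW_c(t)$, with $W_c$ a vertex of level $c$. Let $\bH_a=\bH_0+\sum_{c\le a}W_c$. On the components with $b_j<a$ it equals $\bH^a-\Delta_a$, where the \emph{subsystem} $\bH^a$ is a system on $X^a$ with $a$ in the role of $1$. The remaining components are free under $\bH_a$. The propagators are denoted $\bU,\bU_a,\bU^a$.

Factors are bounded on each $\Sigma^r$. Hence all the Dyson and Volterra series below converge in these spaces, locally uniformly in $t-s$. A system \emph{decays locally} if, for some $r$,
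\begin{equation}\label{eq:LD}
f(t):=\sup_s\|\bU(s+t,s)\|_{\Sigma^r\to\Sigma^{-r}}\in L^2(0,\infty).
\end{equation}

Next come the function spaces. They live on $X\oplus Y$, where $Y$ is any Euclidean space of spectator variables. A set $\mc E$ of bounded functions \emph{generates} the space of distributions $u$ such that
$$
\Big|\int u\cdot\varphi\Big|\le C\sup_{e\in\mc E}\Big|\int e\cdot\varphi\Big|\quad\text{for all }\varphi\in\Sc,
$$
normed by the least $C$. This norm obeys Minkowski's inequality for weak integrals and is lower semicontinuous under limits in $\Sc'$. The norm of an operator that is continuous on $\Sc'$ can be computed on $\mc E$.

Let $e_{B,k}=e^{i\la Bx,x\ra/4+ik\cdot x}$, with $B$ real symmetric and $k$ real. Let $\A[Q]$ be generated by all $e_{B,k}\e_j$ with $B\ge Q$, and set $\A_\tau=\A[\tau^{-1}]\subset L^\infty$. Up to a constant, the generators of $\A_\tau$ are the free kernel at time $\tau$ times the chirps with $B\ge0$. Let $\A_\tau^\circ$ be generated by those $e_{B,k}\e_j$ for which $B\ge\tau^{-1}$ and, in addition, $B\ge1$ on some three-dimensional subspace of $X_{b_j}\oplus Y$.

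\begin{definition}
Let $\gamma=(\nu+\dim Y)/2$ and $\kappa_\theta(\tau,t)=\tau^{-\theta}+(1+t)^{-\theta}$. A family $A$ belongs to $\W$ if there are $\theta\in(1,\frac32]$ and $T\ge1$ such that, for all $s\in\R$, $t\ge0$ and $\tau\ge T$,
\begin{align}
\|A(s+t,s)\|_{\A_\tau\to\A_{\tau+t}}&\le C\Big(\frac\tau{\tau+t}\Big)^\gamma,\label{eq:B}\\
\|A(s+t,s)\|_{\A^\circ_\tau\to\A_{\tau+t}}&\le C\Big(\frac\tau{\tau+t}\Big)^\gamma\kappa_\theta(\tau,t).\label{eq:K}
\end{align}
\end{definition}

\begin{theorem}\label{thm:main}
Suppose $\bH^a$ decays locally for all $0<a\le1$. Then $\bU(t,s)\otimes e^{i(t-s)\Delta_Y}\in\W$ for every $Y$.
\end{theorem}

The proof uses two lemmas, whose proofs are given afterwards.

\begin{lemma}\label{lem:free}
\begin{enumerate}
\item[(a)] Let $Z$ be a subspace of dimension $\ell$. For $\tau>0$ and $t\geq0$, the operator $e^{it\Delta_Z}$ maps $\A_\tau$ to $\A_{\tau+t}$ with norm at most $(\tau/(\tau+t))^{\ell/2}$. On generators with $B\ge1$ on a three-dimensional subspace of $Z$, there is an extra factor $C\kappa_{3/2}(\tau,t)$.
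\item[(b)] Uniformly in $\tau\ge1$, factors are bounded on $\A_\tau$ and vertices map $\A_\tau$ to $\A_\tau^\circ$. Multiplication factors are bounded on $\A_\tau$ uniformly in $\tau>0$.
\item[(c)] Let $r>2d$ and $\tau\ge1$. Then $\Sigma^r\subset\A_\tau$, and $\|L\otimes1_Y\|_{\A_\tau\to\A_\tau}\les\|L\|_{\Sigma^{-r}\to\Sigma^r}$, uniformly in $\tau$.
\end{enumerate}
\end{lemma}

By downward recursion, choose numbers $\epsilon_a$ such that
\begin{equation}\label{eq:mobius}
\sum_{p\le a<1}\epsilon_a=1\quad\text{for every }p<1.
\end{equation}
Averaging the Duhamel formulas for the operators $\bH_a$ gives
\begin{equation}\label{eq:WVW}
\bU=F+I*\bU=F+\bU*I',
\end{equation}
where
$$
F=\sum_{a<1}\epsilon_a\bU_a,\qquad I=-i\sum_{a<1}\epsilon_a\bU_a(\bH-\bH_a),\qquad I'=-i\sum_{a<1}\epsilon_a(\bH-\bH_a)\bU_a .
$$
Let $K$ and $K'$ be the $m$-fold convolution powers of $1_{t-s\le S}I$ and $1_{t-s\le S}I'$. They vanish for $t-s>mS$.

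\begin{lemma}\label{lem:connected}
Given $r$, there is an $m$ such that, for each $S$, the operators $K(t,s)$ and $K'(t,s)$ on $X$ are uniformly bounded from $\Sigma^{-r}$ to $\Sigma^r$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on the top partition, and suppress the factor $e^{i(t-s)\Delta_Y}$. Let $a<1$. Apply the inductive hypothesis to $\bH^a$ with spectator space $X_a\oplus Y$, and Lemma~\ref{lem:free}(a) to the free components. This shows that $\bU_a\in\W$, say with $\theta=\theta_0$ for all $a<1$.

For $A\in\W$, let $[A]$ be the best constant in \eqref{eq:K}, and let $\|A\|$ be the larger of the best constants in \eqref{eq:B} and \eqref{eq:K}. For $\tau\geq1$ one has
$$
\int_0^t\kappa_\theta(\tau+u,t-u)\,du\les1,\qquad \int_0^t\kappa_\theta(\tau+u,t-u)\kappa_\theta(\tau,u)\,du\les\kappa_\theta(\tau,t).
$$
With Lemma~\ref{lem:free}(b), this gives for every vertex $W$
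\begin{equation}\label{eq:algebra}
\|A_1W*A_2\|\le C[A_1]\,\|A_2\|,
\end{equation}
where $C$ does not depend on $T$.

\emph{Step 1: a parametrix.} Fix $r>2d$, as large as needed for \eqref{eq:LD}, and take $m$ from Lemma~\ref{lem:connected}. Fix $1<\theta<\theta_0$ and let $T=S$ be large. With these parameters, both $1_{t-s\le S}\bU_a$ and $1_{t-s>S}\bU_a$ have norms bounded independently of $S$, and
$$
[1_{t-s>S}\bU_a]\les S^{\theta-\theta_0}.
$$
Put $E=I^{*m}-K$ and $E'=I'^{*m}-K'$. Apart from one vertex at an end, $E^{*l}$ and $E'^{*l}$ are sums of at most $C^l$ chains of $ml$ such truncated propagators joined by vertices. Each chain has at least $l$ truncations to $t-s>S$. By \eqref{eq:algebra} its norm is at most $C^lS^{(l-1)(\theta-\theta_0)}$.

For large $S$ it follows that $\mc N=\sum_{l\ge1}E^{*l}$ has the form $\sum_cA_cW_c$, and $\mc N'=\sum_{l\ge1}E'^{*l}$ has the form $\sum_cW_cA'_c$, with $A_c,A_c'\in\W$. Iterate \eqref{eq:WVW} $m$ times and invert $1-E$ and $1-E'$. The result is
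\begin{equation}\label{eq:param}
\bU=G+A*\bU=G'+\bU*A',\qquad A=K+\mc N*K,\quad A'=K'+K'*\mc N',
\end{equation}
with $G,G'\in\W$ by \eqref{eq:algebra}.

Now take $Y=\{0\}$, so that $\gamma=\nu/2\ge\frac32$. Lemma~\ref{lem:connected}, the embeddings $\Sigma^r\subset\A_\tau\subset L^\infty\subset\Sigma^{-r}$, and \eqref{eq:B} give, for $\tau\ge T$,
\begin{align}
\|G(s+t,s)\|_{\Sigma^r\to\A_{T+t}}+\|A(s+t,s)\|_{\Sigma^{-r}\to\A_{T+t}}&\les(1+t)^{-\gamma},\label{eq:out}\\
\|G'(s+t,s)\|_{\A_\tau\to\Sigma^{-r}}+\|A'(s+t,s)\|_{\A_\tau\to\Sigma^r}&\les\Big(\frac{\tau}{\tau+t}\Big)^{\gamma}.\label{eq:in}
\end{align}
So far only the proper subsystems have been used.

\emph{Step 2: the function $f$ in \eqref{eq:LD} is $O(t^{-\gamma})$.} Write
$$
\bU(s+t,s)=\bU(s+t,s+t_1)\,\bU(s+t_1,s).
$$
Expand the left factor as $G'+\bU*A'$ and the right factor as $G+A*\bU$. Each of the four products that appear in the middle is controlled by \eqref{eq:out} and \eqref{eq:in}. With $d\mu=\delta_0+f(u)\,du$, we get
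$$
f(t)\les\int_{[0,t_1]}\int_{[0,t-t_1]}(1+t-u_1-u_2)^{-\gamma}\,d\mu(u_2)\,d\mu(u_1).
$$
Integrating over $t_1\in[0,t]$ yields
\begin{equation}\label{eq:riccati}
tf(t)\les(\mu*k*\mu)(t),\qquad k(t)=(1+t)^{1-\gamma}.
\end{equation}

Let $\Phi(t)=\mu([0,t])$. Since $\int_0^tk\les t^{1/2}$, integrating \eqref{eq:riccati} over $[t,2t]$ gives
$$
\Phi(2t)\le\Phi(t)+Ct^{-1/2}\Phi(2t)^2 .
$$
The hypothesis $f\in L^2$ implies $\Phi(t)=o(t^{1/2})$. So $\Phi(2t)\le2^{1/8}\Phi(t)$ for large $t$, whence $\Phi(t)\les t^{1/8}$. Then $\Phi(2t)-\Phi(t)\les t^{-1/4}$, so $\Phi$ is bounded.

In the convolution \eqref{eq:riccati}, one of the three variables is at least $t/3$. For large $t$ this gives
$$
f(t)\le Ct^{-\gamma}+Ct^{-1/2}\sup_{[t/3,t]}f .
$$
The function $f$ is locally bounded, so the last term can be absorbed in $\sup_{t\le t_0}(1+t)^\gamma f(t)$, uniformly in $t_0$. Therefore $f(t)\les(1+t)^{-\nu/2}$.

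\emph{Step 3.} Return to a general $Y$. By \eqref{eq:param},
$$
\bU=G+A*G'+(1+\mc N)*L*(1+\mc N'),\qquad L=K*\bU*K'.
$$
On $X$, Step 2 shows that $\|L(s+t,s)\|_{\Sigma^{-r}\to\Sigma^r}\les(1+t)^{-\nu/2}$. By Lemma~\ref{lem:free}(a) and (c), on $X\oplus Y$ we have
$$
\|L(s+t,s)\|_{\A_\tau\to\A_{\tau+t}}\les\Big(\frac\tau{\tau+t}\Big)^\gamma\Big(\frac{\tau+t}{\tau(1+t)}\Big)^{\nu/2}.
$$
For $\tau\geq1$ the last fraction is at most $1$, and
\begin{equation}\label{eq:3G}
\frac{\tau+t}{\tau(1+t)}\le\frac1\tau+\frac1{1+t}.
\end{equation}
Since $\nu\ge3$, this proves $L\in\W$. Now \eqref{eq:algebra} gives $\bU\in\W$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
(a) For $B>0$, the function $e_{B,k}$ is a unimodular multiple of a translate of $e_{B,0}$. Let $\pi$ project onto $Z$. Taking Fourier transforms,
$$
e^{it\Delta_Z}e_{B,0}=\det(1+t\pi B\pi)^{-1/2}e_{B',0},\qquad B'^{-1}=B^{-1}+t\pi\le\tau+t .
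$$
The determinant is at least $(1+t/\tau)^\ell$. In the second case it is at least $(1+t/\tau)^{\ell-3}(1+t)^3$, by the min-max principle, and \eqref{eq:3G} applies.

(b) If $w\in\Sc(X^c)$ and $\Lambda\ge0$, then $we^{-i\Lambda|x^c|^2/4}$ has an integrable Fourier transform on $X^c$. Hence multiplication by $w$ maps $\A[Q]$ to $\A[Q+\Lambda\pi^c]$, uniformly in $Q$.

A rank one factor sends $e_{B,k}$ to $\phi(x^c)\int\overline{\psi(y)}\,e_{B,k}(y+x_c)\,dy$. For each $y$, the function $e_{B,k}(y+x_c)$ is a unimodular multiple of some $e_{\pi_cB\pi_c,k'}(x)$. If $Q\ge0$ and $\tau\ge1$, then
$$
\pi_c(\tau^{-1}+Q)\pi_c+(1+\|Q\|)\pi^c\ge\tau^{-1}+Q/2 .
$$
So every factor of level $c$ maps $\A[\tau^{-1}+Q]$ to $\A[\tau^{-1}+Q/2+\Lambda\pi^c]$, with a norm independent of $\tau\geq1$.

Now $\sum_i\pi^{c_i}$ dominates a positive multiple of the projection onto $\sum_iX^{c_i}$. Taking $\Lambda$ large, we see that a product of level $c$ maps $\A_\tau$ to $\A[\tau^{-1}+\pi^c]$. By (V1), $\dim(X^c\cap X_{b_j})\ge3$ for every nonzero row $j$ of a vertex of level $c$.

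(c) The argument for (b) bounds $\|g_z\|_{\A_1}$ and $\||g_{z'}\ra\la g_z|\otimes1_Y\|_{\A_\tau\to\A_\tau}$ uniformly in $z,z'$. Expand in the functions $g_z$. The coefficients $\la g_{z'},Lg_z\ra$ are bounded by $C(1+|z|)^{-r}(1+|z'|)^{-r}\|L\|$, which is integrable.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:connected}]
Expand each $\bU_a$ in its Dyson series. A word $(c_1,\dots,c_l)$ of vertex levels, with $p=c_1\vee\dots\vee c_{l-1}$, occurs in $\bU_a(\bH-\bH_a)$ exactly when $p\le a$ and $p\vee c_l\not\le a$. By \eqref{eq:mobius}, it occurs in $I$ with coefficient one if $p<1=p\vee c_l$, and otherwise not at all.

Thus $K(t,s)$ is a sum over distinct words, each made of $m$ consecutive blocks with join $1$, of the terms
\begin{equation}\label{eq:word}
(-i)^le^{-i(t-s)\bH_0}\int\tilde W_{c_1}(u_1)\cdots\tilde W_{c_l}(u_l)\,du,\qquad \tilde W_c(u)=e^{iu\bH_0}W_c(s+u)e^{-iu\bH_0}.
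\end{equation}
Here $u_l=0$, and the other variables run over part of the simplex $mS\ge u_1\ge\dots\ge u_{l-1}\ge0$. For $K'$ the fixed variable is $u_1$ instead, and the rest of the proof is the same. The first operator in \eqref{eq:word} is bounded on $\Sigma^r$ and can be ignored.

A factor of level $c$ has coefficients $\la g_{z'},\,\cdot\,g_z\ra$ bounded by $C_q(1+|z'-z|)^{-q}(1+|x^c|)^{-2}$ for every $q$. By the reproducing formula, so does a product of level $c$.

Write $e^{iu\Delta_{b_j}}=e^{iu\Delta}e^{-iu\Delta^{b_j}}$. By (V2), the operators $e^{\pm iu\Delta^{b_j}}$ in $\tilde W_c(u)$ are absorbed into the rank one factors at the two ends. For bounded $u$, the coefficients of $e^{iu\Delta}$ decay rapidly away from $z'=(x+2u\xi,\xi)$. Therefore, for $0\le u\le mS$,
$$
|\la g_{z'},\tilde W_c(u)g_z\ra|\le C_q(1+|z'-z|)^{-q}\,\omega_c(u,z),\qquad \omega_c(u,z)=(1+|x^c+2u\xi^c|)^{-2}.
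$$

In each of the $m-1$ blocks that do not contain the fixed variable, mark at most $d$ letters whose join is $1$. Compose the last bound $l$ times, keeping $\omega$ only for the marked letters. Moving a weight to the point $z$ costs $C\prod_i(1+|z_i-z_{i+1}|)^2$, where the $z_i$ are the successive phase space variables. This cost is incurred at most $md$ times. So, for every $q$, the integrand of \eqref{eq:word} has coefficients bounded by
$$
C^l(1+|z'-z|)^{-q}\prod_{i\text{ marked}}\omega_{c_i}(u_i,z).
$$

By considering the cases $|x^c|\gtrless4mS|\xi^c|$, one finds $\int_0^{mS}\omega_c(u,z)\,du\les(1+|z^c|)^{-1}$. The product of these quantities over the marked letters of one block is $O((1+|z|)^{-1})$, because their join is $1$. For $l>md$, the unmarked variables contribute at most $C^l/(l-1-md)!$. The sum over all words therefore converges, and it is bounded by
$$
C(1+|z'-z|)^{-q}(1+|z|)^{-(m-1)}.
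$$
Take an integer $q>r+d$ and $m=2q+1$. The bound is then at most $C(1+|z|)^{-q}(1+|z'|)^{-q}$, which suffices.
\end{proof}

We need two consequences. In both, $\bU(t,s)$ is assumed to be a contraction on $L^2$.

\begin{corollary}\label{cor:cook}
Under the hypotheses of Theorem~\ref{thm:main}, $e^{it\bH_0}\bU(t,s)$ converges strongly as $t\to+\infty$.
\end{corollary}

\begin{proof}
The transposed operator $\bH(-t)^T$ is a system with propagator $\bU^\dagger(t,s)=\bU(-s,-t)^T$. Its subsystems decay locally, so $\bU^\dagger\in\W$.

For any vertices $W_1,\dots,W_l$, apply the chain $\bU^\dagger W_1*\dots*\bU^\dagger W_l$ to $e^{i|x|^2/4\tau+ik\cdot x}\e_j$. Use Lemma~\ref{lem:free}(b), \eqref{eq:K} and \eqref{eq:algebra}, and let $\tau\to\infty$. The image of $e^{ik\cdot x}\e_j$ is then bounded pointwise by $C(1+t-s)^{-\theta}$, uniformly in $k$. By transposition, for any vertices $W_1,\dots,W_l$,
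$$
\big\|\mc F\big[(W_1\bU*\dots*W_l\bU)(t,s)\psi\big]\big\|_{L^\infty}\les(1+t-s)^{-\theta}\|\psi\|_{L^1},
$$
where $\mc F$ is the Fourier transform in $x$.

The commutator of a derivative with a vertex is again a vertex, and $[\partial,\bU]=-i\bU*[\partial,\bH]\bU$. So every derivative of $W_c(t)\bU(t,s)\psi$ is a finite sum of such chains applied to derivatives of $\psi$. For $\psi\in\Sc$, Plancherel's theorem now gives
$$
\|W_c(t)\bU(t,s)\psi\|_{L^2}\le C_\psi(1+t-s)^{-\theta}.
$$
This is integrable in $t$, and Cook's argument finishes the proof.
\end{proof}

\begin{corollary}\label{cor:damping}
Suppose $\bH^a$ decays locally for $0<a<1$. Let $\Gamma$ project onto sufficiently many Hermite functions in each component. Then the system $\bH-i\Gamma$ decays locally.
\end{corollary}

\begin{proof}
The operator $\Gamma$ is a vertex of level $1$. Let $u(t)$ be the solution for $\bH-i\Gamma$ with $u(0)=\psi\in\Sigma^r$. The energy identity gives $\int_0^\infty\|\Gamma u\|_{L^2}^2\,dt\le\|\psi\|_{L^2}^2$.

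Duhamel's formula and \eqref{eq:param} for $\bH$ give $u=G\psi-G*\Gamma u+A*u$. Given $\varepsilon>0$, we can choose $\Gamma$ so that
$$
\|u\|_{-r}\le\varepsilon\|u\|_{L^\infty}+C\|\Gamma u\|_{L^2},
$$
since $L^\infty\subset\Sigma^{1-r}$. The kernel in \eqref{eq:out} is integrable and does not depend on $\Gamma$. For small $\varepsilon$, Young's inequality and absorption on bounded time intervals yield $\|u\|_{L^2_tL^\infty_x}\les\|\psi\|_r$.

Sum over an orthonormal basis of $\Sigma^{r+d+1}$. The Hilbert--Schmidt embedding shows that the norm of the propagator from $\Sigma^{r+d+1}$ to $\Sigma^{-r}$ is square integrable when $s=0$. The supremum over $s$ in \eqref{eq:LD} is then handled by periodicity, since propagation over times at most $1$ is bounded on each $\Sigma^r$.
\end{proof}

\section{Completeness in the presence of bound clusters}\label{sec:AC}

In this section $V_\alpha\in\Sc(\T\times\R^n)$.

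\begin{theorem}\label{thm:AC}
Suppose every $a$ with $0<a<1$ is regular. Then, for each sign, the ranges of the operators $\Omega^\pm_{a,\phi}$ span the absolutely continuous subspace of $M$, and the system is asymptotically complete.
\end{theorem}

The last clause uses the theorem of M{\o}ller and Skibsted \cite{MS} that, for such potentials, $M$ has no singular continuous spectrum. Nothing else depends on that result.

\begin{theorem}\label{thm:kernel}
If every $a\neq0$ is regular, then
$$
|(U(t,s)P_c(s))(x,y)|\les|t-s|^{-d/2}+|t-s|^{-\nu/2}.
$$
\end{theorem}

Replacing $V(t)$ by $V(-t)$ and conjugating preserves regularity, so we consider forward time only.

Choose an orthonormal set of eigenfunctions spanning the point subspace of each $M^a$, $a<1$. Index these channels as $(b_j,\phi_j)$, $j\in\mc J$, with $j=0$ the free channel and $\lambda_0=0$. If $M^{b_j}\phi_j=e^{-i\lambda_j}\phi_j$, then $\phi_j(t)=e^{it\lambda_j}U^{b_j}(t,0)\phi_j$ is periodic. These data define $\bH_0$. Both theorems follow from the next lemma.

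\begin{lemma}\label{lem:reduction}
Suppose every $a$ with $0<a<1$ is regular. There are a system $\bH$ and a periodic unitary $\mc R(t)$, which is a product of operators of the form $1-(\text{matrix of sums of rank one factors})$, with the following properties.
\begin{enumerate}
\item[(i)] $\bH^a$ decays locally for $0<a<1$.
\item[(ii)] $\bU(t,s)=\mc R(t)\big(U(t,s)\oplus U'(t,s)\big)\mc R(s)^*$. Here $U$ acts on component $0$, and $U'$ is a contraction on the other components that satisfies \eqref{eq:LD}.
\item[(iii)] For $j\in\mc J$ and $g\in L^2(X)$ there is $g'\in L^2(X_{b_j})$ such that component $0$ of $\mc R(t)^*e^{-it\bH_0}g\e_j$ equals $U^{b_j}(t,0)\phi_j\otimes e^{it\Delta_{b_j}}g'+o(1)$ in $L^2$ as $t\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:AC}]
The ranges lie in the absolutely continuous subspace by the intertwining property. Conversely, let $\psi$ have a bounded spectral density for $M$. Such vectors are dense in that subspace, and they satisfy $\sum_l|\la\varphi,M^l\psi\ra|^2\les\|\varphi\|^2$ for all $\varphi\in L^2$.

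Put $u(t)=\mc R(t)(U(t,0)\psi\,\e_0)$, which solves the equation for $\bH$. Take $\Gamma$ from Corollary~\ref{cor:damping}, and let $\bU_\Gamma$ be the propagator of $\bH-i\Gamma$. Since $\Gamma$ has finite rank and $\mc R$ is periodic, $\int_0^\infty\|\Gamma u\|^2dt<\infty$.

The difference $v(t)=u(t)-\bU_\Gamma(t,T)u(T)$ vanishes at $t=T$ and solves $\partial_tv=-i\bH v-\Gamma v+\Gamma u$. Hence
$$
\sup_{t\ge T}\|v(t)\|^2\le\int_T^\infty\|\Gamma u\|^2\,dt,
$$
which tends to zero as $T\to\infty$. By Corollary~\ref{cor:cook}, $e^{it\bH_0}\bU_\Gamma(t,T)u(T)$ converges for each $T$. So $e^{it\bH_0}u(t)$ converges. Part (iii) of the lemma now gives $\psi=\sum_j\Omega^+_{b_j,\phi_j}g_j'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
We first record that, for a regular partition $a$, the family $U^a(t,s)P^a_c(s)$ satisfies \eqref{eq:LD}. Indeed, polarization and the uniform boundedness principle give
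$$
\sum_l|\la\varphi,(M^a)^lP_c^a\psi\ra|^2\les\|\varphi\|_{r}^2\|\psi\|_{r}^2
$$
for some $r$. Summing over orthonormal bases of $\Sigma^{r+d+1}$ and using periodicity proves the claim.

Let $P=\mc R\big((1-P_c(t))\oplus0\big)\mc R^*$, a vertex of level $1$. The propagator of $\bH-iP$ is obtained from (ii) by replacing $U$ with
$$
U(t,s)\big(P_c(s)+e^{-(t-s)}(1-P_c(s))\big).
$$
It decays locally, so it belongs to $\W$ by Theorem~\ref{thm:main}. By Lemma~\ref{lem:free}(b), $\mc R$, $\mc R^*$ and $P_c(s)$ are bounded on $\A_\tau$ for $\tau\ge1$. Hence, for some $T$ and all $t\ge s+T$,
$$
\|U(t,s+T)P_c(s+T)\|_{\A_T\to L^\infty}\les(t-s)^{-\nu/2}.
$$

The free kernel $e^{i\tau\Delta}\delta_y$ lies in $\A_\tau$ with norm at most $(4\pi\tau)^{-d/2}$. By Lemma~\ref{lem:free}(a) and (b), the $l$th Dyson term of $U(s+\tau,s)\delta_y$ has norm at most $\tau^{-d/2}(C\tau)^l/l!$ in $\A_\tau$. Taking $\tau=T$ finishes the case $t\ge s+T$. Taking $\tau=t-s$ covers the case $t\le s+T$, where the contribution of $1-P_c(s)$ is bounded.
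\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
For $j\ne0$, fix a unit vector $\chi_j\in\Sc(X^{b_j})$ and put
$$
h_j=\lambda_j-\Delta_{b_j}-i|\chi_j\ra\la\chi_j| .
$$
Begin with the system $H\oplus\bigoplus_{j\ne0}(\lambda_j-\Delta_{b_j})$. We treat the partitions $0<c<1$ one at a time, smaller ones first, and attach a periodic unitary $R_c(t)$ to each. Throughout, for every $a$, we maintain
\begin{equation}\label{eq:invariant}
\bU_a(t,s)=\mc R_a(t)\Big[\big(U^a(t,s)\otimes e^{i(t-s)\Delta_a}\big)\oplus\bigoplus_{j\ne0}e^{-i(t-s)h_j'}\Big]\mc R_a(s)^* .
\end{equation}
Here $\mc R_a$ is the product of the $R_c$ already constructed with $c\le a$, later ones on the left. Also $h_j'=h_j$ if $b_j\le a$ and $b_j$ has been treated, and $h_j'=\lambda_j-\Delta_{b_j}$ otherwise. Components with untreated $b_j\neq0$ are not touched by any vertex or by any $R_c$.

To treat $c$, use the current $\mc R_c$ to define $\tilde\phi_j(t)=\mc R_c(t)(\phi_j(t)\e_0)$ for all $j$ with $b_j=c$. These are orthonormal Schwartz functions on $X^c$, supported in the components $l$ with $b_l<c$. With sums over these $j$, let
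$$
R_c=1-\sum_j|\tilde\phi_j-\chi_j\e_j\ra\la\tilde\phi_j-\chi_j\e_j|,\qquad P^c=\sum_j|\tilde\phi_j\ra\la\tilde\phi_j| .
$$
The reflection $R_c$ exchanges $\tilde\phi_j$ with $\chi_j\e_j$ and fixes their orthogonal complement. Replace $\bH$ by
$$
\bH_c-iP^c+R_c(\bH-\bH_c)R_c .
$$
The operator $P^c$ is a vertex of level $c$. If $W_b$ is a vertex with $b\not\le c$, then $R_cW_bR_c-W_b$ is a vertex of level $b\vee c>c$. Rules (V1) and (V2) hold for it because the new rank one factors have level $c$ and involve only components with $b_l\le c$. So the new operator is a system. Its part $\bH_a$ is unchanged if $a\not\ge c$, and equals $\bH_c-iP^c+R_c(\bH_a-\bH_c)R_c$ if $a\ge c$.

Under the old $\bU_c$, both $\tilde\phi_j(t)\otimes g$ and $\chi_j\e_j\otimes g$ evolve by $g\mapsto e^{-it(\lambda_j-\Delta_c)}g$. The orthogonal complement of all these vectors is invariant, by \eqref{eq:invariant}. Now add the damping $-i|\chi_j\ra\la\chi_j|$ to the components with $b_j=c$, and conjugate the resulting propagator by $R_c(t)$ and $R_c(s)$. The only effect of the conjugation is to move the damping onto $\tilde\phi_j$, so we obtain the propagator of $\bH_c-iP^c$. By Duhamel's formula, the same operation turns the old $\bU_a$ into the new one for each $a\ge c$. This preserves \eqref{eq:invariant}. At the end we set $\mc R=\mc R_1$.

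After the step at $c$, the subsystem $\bH^c$ never changes again. Up to conjugation by operators bounded on every $\Sigma^r$, its propagator is the direct sum of
$$
U^c(t,s)\big(P_c^c(s)+e^{-(t-s)}(1-P_c^c(s))\big)
$$
and the flows of the $h_j$ on $X^c$ with $0<b_j<c$. The first summand satisfies \eqref{eq:LD} by regularity, as shown in the first paragraph of the preceding proof. Each of the others is a free flow in at least three variables times a bounded family of the form $1-(\text{rank one factor})$. It therefore has norm $O((t-s)^{-3/2})$ from $\Sigma^r$ to $\Sigma^{-r}$, by Lemma~\ref{lem:free}. This proves (i), and (ii) follows in the same way from \eqref{eq:invariant} with $a=1$.

For (iii), write $b=b_j$. By density we may take $g=g_1(x^b)g_2(x_b)$ with both factors Schwartz. Apply the reflections in $\mc R^*$ to $e^{-it\bH_0}g\e_j$, latest first.

Suppose a state has the form $p(t,x^b)\otimes e^{it\Delta_b}g_2$, with $p$ bounded in $\Sc$. Reflections $R_c$ with $c\le b$ preserve this form. If $c\not\le b$, then $R_c$ changes the state by $o(1)$, because its mass in any region $|x^c|\le C$ tends to zero. So only the reflections with $c\le b$ matter, and for $j=0$ there are none.

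For $j\ne0$, the first to act is $R_b$. It turns $\chi_j\e_j$ into $\tilde\phi_j(t)$, and the remaining reflections turn this into $\phi_j(t)\e_0$. The part of $g_1$ orthogonal to $\chi_j$ stays in component $j$. Thus (iii) holds with $g'=\la\chi_j,g_1\ra g_2$.
\end{proof}

\section{Generic potentials}\label{sec:generic}

Fix $\delta>2$ and let $\rho(x)^2=\sum_\alpha\la x^\alpha\ra^{-\delta}$.

\begin{theorem}\label{thm:generic}
Let $\mc V$ be $C^m_\delta$ or the real Schwartz space on $\T\times\R^n$. There is an open dense set of families $(V_\alpha)$ in $\mc V$ for which the following hold.
\begin{enumerate}
\item[(i)] $\int_\R\|\rho\,U(t,s)\psi\|_{L^2}^2\,dt\les\|\psi\|^2_{L^2}$.
\item[(ii)] The operators $\lim_{t\to\pm\infty}U(0,t)e^{it\Delta}$ exist and are unitary. In particular the system is asymptotically complete.
\item[(iii)] $U(t,s)$ is uniformly bounded on $H^m$ (for every $m$ in the Schwartz case).
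\item[(iv)] In the Schwartz case, every $a\ne0$ is regular, no $M^a$ with $a\ne0$ has an eigenvalue, and $|U(t,s)(x,y)|\les|t-s|^{-d/2}$.
\end{enumerate}
\end{theorem}

In this section, $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2((-\infty,T]\times X)$. All functions vanish for large negative times, and constants never depend on $T$. Put
$$
\|u\|_-=\|\rho u\|,\qquad \|f\|_+=\|\rho^{-1}f\|,\qquad \D=\partial_t-i\Delta .
$$
Since $\rho(x+h)\les\la h\ra^{\delta/2}\rho(x)$, convolution with a Schwartz function of some of the variables is bounded in both norms, uniformly under dilations that concentrate it.

If $Z(t)$ is a bounded family of operators, we call $\D+Z$ \emph{smoothing} when $(\D+Z)u=f$ implies $\|u\|_-\les\|f\|_+$. The operator $\D$ is smoothing. This is Plancherel's theorem applied to the bound
$$
\sup_{z\notin\R}\big\|\la x^\alpha\ra^{-\delta/2}(-\Delta-z)^{-1}\la x^\beta\ra^{-\delta/2}\big\|_{L^2\to L^2}<\infty
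$$
of Iorio and O'Carroll \cite{IO}, valid for all pairs $\alpha,\beta$ when $n\ge3$ and $\delta>2$; see also the proof of \cite[Theorem XIII.27]{RS}. The main step is the following.

\begin{proposition}\label{prop:drive}
Let $V_\alpha\in C_c^\infty(\T\times\R^n)$ be real. There is an $R$ with this property. For every $m$ and $\varepsilon>0$ there are real smooth $W_\alpha$ on $\T\times\R^n$, supported in $|y|\le R$ and with $\|W_\alpha\|_{C^m}<\varepsilon$, such that $\D+i\sum_\alpha(V_\alpha+W_\alpha)$ is smoothing.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $V=\sum V_\alpha$. By a Neumann series, the smoothing property of $\D+iV$ survives any perturbation bounded by a small multiple of $\rho^2$. It therefore defines an open set. This set is dense by Proposition~\ref{prop:drive}, since $C_c^\infty$ is dense in $\mc V$. Let $V$ belong to it. Taking adjoints gives the same estimate backward in time.

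For $V=0$, (i) follows from the smoothing property by a $TT^*$ argument. In general, $U(t,s)\psi-e^{i(t-s)\Delta}\psi$ solves the equation with source $-iVe^{i(t-s)\Delta}\psi$, which proves (i).

Next, the time derivative of the inner product of $e^{it\Delta}\varphi$ with $U(t,0)\psi$ is bounded by $C\|\rho e^{it\Delta}\varphi\|_{L^2}\|\rho U(t,0)\psi\|_{L^2}$. By (i) and the Cauchy--Schwarz inequality, both $U(0,t)e^{it\Delta}$ and its adjoint converge strongly. This is (ii).

For (iii), differentiate the equation. By induction on the order, each derivative of the solution has a source bounded in $\|\cdot\|_+$. So it is bounded in $\|\cdot\|_-$, and then in $L^\infty_tL^2_x$ by the energy identity.

For (iv), translate to infinity along a vector of $X_a$ that lies in no $X_\beta$ with $\beta\not\le a$. Then $U$ converges strongly to $U^a\otimes e^{i(t-s)\Delta_a}$. By Fatou's lemma, (i) holds for $U^a$ with the weight $\la x^\alpha\ra^{-\delta/2}$, for any $\alpha\le a$. If $\phi\in\Sc(X^a)$ and $t\in[l,l+1]$, then $\la\phi,(M^a)^l\psi\ra_{L^2}$ is the inner product of $U^a(t,l)\phi$ with $U^a(t,0)\psi$, and the first of these is bounded in $\Sc$. So this sequence is square summable for every $\psi\in L^2$. That excludes eigenvalues and gives regularity. Theorem~\ref{thm:kernel} now applies with $\nu=d$.
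\end{proof}

To prove the proposition, we first add absorption, which makes the smoothing property easy. We then trade the absorption, one pair at a time, for a weak real potential that ejects that pair at high speed.

Fix a pair $\alpha$. Write $y=x^\alpha=(y_1,y')$ and $D=-i\partial_{y_1}$. Below, ``frequency'' refers to the variable dual to $y_1$. Fix an even $\eta\in C_c^\infty(-2,2)$ with $0\le\eta\le1$ and $\eta=1$ on $[-1,1]$.

\begin{lemma}\label{lem:fast}
Let $Z$ be a bounded function with $\re Z\ge0$. Suppose $(\D+Z)\Psi=g$, where $\Psi$ has frequencies in a compact subset of $[\Lambda,\infty)$. Let $w(y_1)$ be real and Schwartz, with frequencies in $[-\Lambda/2,\Lambda/2]$, and let $p=\int_{y_1}^\infty w^2$. Then
\begin{equation}\label{eq:flux}
\Lambda\|w\Psi\|^2\le2\re\la p\Psi,g\ra .
\end{equation}
In particular, for $\Lambda\ge2$ and any $R$,
\begin{equation}\label{eq:ls}
\Lambda\|1_{|y_1|\le R}\Psi\|^2\le C_R\|\Psi\|_-\|\D\Psi\|_+ .
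\end{equation}
The bound \eqref{eq:ls} also holds with $y_1$ replaced by any $\pm y_l$.
\end{lemma}

\begin{proof}
We have $i[-\Delta,p]=-2wDw$, and $w\Psi$ has frequencies at least $\Lambda/2$. Integrate the time derivative of $\int p|\Psi|^2dx$ and discard the terms of favorable sign. This gives \eqref{eq:flux}. For \eqref{eq:ls}, take $Z=0$ and a fixed $w$ with frequencies in $[-1,1]$ such that $w\ge1$ on $[-R,R]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:drive}]
Choose $R$ and a real $\chi\in C_c^\infty(\{|y|<R\})$ equal to $1$ on the spatial supports of all the $V_\beta$. Write $\chi_\beta=\chi(x^\beta)$.

Suppose $(\D+iV+\sum\chi_\beta^2)u=f$. The energy identity gives $\sum\|\chi_\beta u\|^2\le\|u\|_-\|f\|_+$, and the free estimate gives $\|u\|_-\les\|f\|_++\sum\|\chi_\beta u\|$. So this operator is smoothing. By induction over the pairs, it suffices to prove the following.

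\medskip
\emph{Claim. Let $Z$ be a sum of functions in $C_c^\infty(\T\times X^\beta)$ with $\re Z\ge0$. Let $\chi=\chi_\alpha$, and suppose $\D+Z+\chi^2$ is smoothing. Then $\D+Z+i\mu W$ is smoothing for some real smooth $\mu W(t,y)$ that is periodic in $t$, supported in $|y|\le R$, and arbitrarily small in $C^m$.}
\medskip

\emph{Step 1: absorbing only low frequencies.} Let $P=\prod_l\eta(-i\partial_{y_l}/\Lambda)$ and $\Gamma=P\chi^2P\ge0$. Then
$$
\chi^2-\Gamma=\chi^2(1-P^2)-[P,\chi^2]P .
$$
Suppose $(\D+Z+\chi^2)u=f$, so that $\|u\|_-+\|\D u\|_+\les\|f\|_+$. Decompose $1-P^2$ into pieces that are dyadic in one of the variables dual to $\pm y_l$, and apply \eqref{eq:ls} to each. This gives $\|\chi^2(1-P^2)u\|_+\les\Lambda^{-1/2}\|f\|_+$. The commutator term is $O(\Lambda^{-1})\|u\|_-$ in the same norm.

Fix $\Lambda$ large. By a Neumann series, $\D+Z+\Gamma$ is smoothing. Call its inverse $\G$. The energy identity shows that $\re\la f,\G f\ra\ge0$.

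Given a reference size $Q$, call $f$ \emph{centered at} $\xi\in\R$ if $\|(D-\xi)^lf\|_+\le C_lQ$ for all $l$. For solutions we use $\|\cdot\|_-$ instead. Iterated commutators of $y$-derivatives with $Z+\Gamma$ are bounded from $\|\cdot\|_-$ to $\|\cdot\|_+$. By induction on $l$, it follows that $\G$ preserves the property of being centered at $\xi$, uniformly in $\xi$. So does multiplication by $Z$.

We use two consequences, for $k\to\infty$ and $\xi,\xi'$ fixed multiples of $k$.
\begin{itemize}
\item If $f$ and $u$ are centered at $\xi\ne\xi'$, then $\la f,u\ra=O(k^{-\infty})Q^2$, by integration by parts.
\item Let $\sigma$ be smooth, with $\sigma'$ compactly supported and $\sigma=0$ near $\xi/k$. If $u$ is centered at $\xi$, then $\sigma(D/k)u=O(k^{-\infty})Q$. Indeed, $\sigma(D/k)=k^{-l}\sigma_l(D/k)(D-\xi)^l$, where $\sigma_l$ has an integrable, rapidly decreasing kernel for $l\ge2$.
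\end{itemize}
In particular, $\Gamma u=O(k^{-\infty})Q$ if $u$ is centered at $\xi\ne0$.

\emph{Step 2: the emitted flux.} Let $q$ be supported in $|y|\le R$, and suppose $\|\partial_y^\beta q\|+\|\D q\|\le C_\beta Q$ for all $\beta$. Put $E_\xi=e^{i(\xi y_1-\xi^2t)}$ and $\bar q=\int_\R q\,dy_1$. We claim that, as $\xi\to+\infty$,
\begin{equation}\label{eq:golden}
\re\la E_\xi q,\G(E_\xi q)\ra=\frac1{4\xi}\|\bar q\|^2+O(\xi^{-5/4})Q^2 ,
\end{equation}
where the norm of $\bar q$ is taken in the remaining variables.

Take $\sigma\in C_c^\infty(\frac12,2)$ equal to $1$ near $1$, and let $\Psi=\sigma(D/\xi)\G(E_\xi q)$. By Step 1, $\Psi$ differs from $\G(E_\xi q)$ by $O(\xi^{-\infty})Q$ in $\|\cdot\|_-$. Since $\sigma(D/\xi)\Gamma=0$ for large $\xi$, Step 1 also gives
$$
(\D+Z)\Psi=E_\xi q+g,\qquad\|g\|_+=O(\xi^{-\infty})Q .
$$
By \eqref{eq:ls} and the energy identity,
\begin{equation}\label{eq:small}
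\|1_{|y_1|\le R+3}\Psi\|\les\xi^{-1/2}Q,\qquad\|\Psi(T)\|_{L^2}\les\xi^{-1/4}Q .
\end{equation}

Next we show that the emitted wave does not return. Let $w_0\in C_c^\infty(-R-3,-R)$ be real and equal to $1$ on $\Omega=[-R-2,-R-1]$. Put $w=\eta(8D/\xi)w_0$. Then $w-w_0=O(\xi^{-\infty})$ in $\Sc$, so $p=\int_{y_1}^\infty w^2$ is bounded and is $O(\xi^{-\infty})$ on the support of $q$. Apply \eqref{eq:flux} with $\Lambda=\xi/2$ to obtain
\begin{equation}\label{eq:noreturn}
\|1_\Omega(y_1)\Psi\|=O(\xi^{-\infty})Q .
\end{equation}

Let $\zeta(y_1)$ be smooth, equal to $0$ on the left of $\Omega$ and to $1$ on its right. Put $\varphi=\zeta\int_{y_1}^\infty q\,dy_1$. This function is supported in $|y_1|\le R+2$, and
$$
\partial_{y_1}\varphi=-q+\zeta'\bar q,\qquad \|\varphi\|+\|\D\varphi\|+\|\varphi(T)\|_{L^2}\les Q .
$$
Also $\D(E_\xi\varphi)=E_\xi(\D\varphi+2\xi\partial_{y_1}\varphi)$. Pairing the equation for $\Psi$ with $E_\xi\varphi$ gives
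\begin{multline*}
2\xi\la E_\xi q,\Psi\ra=\la\varphi,q\ra+\la E_\xi\varphi,g-Z\Psi\ra+\la E_\xi\D\varphi,\Psi\ra\\
+2\xi\la E_\xi\zeta'\bar q,\Psi\ra-\int\overline{E_\xi\varphi}\,\Psi\,dx\Big|_{t=T}.
\end{multline*}
By \eqref{eq:small} and \eqref{eq:noreturn}, every term on the right after the first is $O(\xi^{-1/4})Q^2$. Finally, $\re\la\varphi,q\ra=\frac12\|\bar q\|^2$. This proves \eqref{eq:golden}.

\emph{Step 3: the perturbation.} Let $J\ge1$ be an integer, and let $k$ be large with $k^2\in2\pi\Z$. Put $k_j=(2J+j)k$ and
$$
W=2\chi(y)\sum_{|j|\le J}\cos\big(k_jy_1-k_j^2t-\pi jy_1/R\big),\qquad\mu=k^{-2m-2}.
$$
Then $W$ has period $1$ in $t$. For fixed $J$, it is bounded uniformly in $k$, and $\mu W\to0$ in $C^m$ as $k\to\infty$.

Suppose $(\D+Z+i\mu W)u=f$. Then $u=v+z$, where $v$ and $z$ solve the coupled equations
$$
z=-i\mu\,\G(Wv),\qquad(\D+Z)v=h:=f+\Gamma z-i\mu Wz .
$$
Let $Q=\|v\|_-$, which is finite. Because $\re\la v,(\D+Z)v\ra\ge0$, we have the basic inequality
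\begin{equation}\label{eq:basic}
\mu^2\re\la Wv,\G(Wv)\ra\le Q\big(\|f\|_++\|\Gamma z\|_+\big).
\end{equation}

To bound the left side from below, write $v=v_0+\G h$ with $v_0=\G\Gamma v$, and set $q=\chi v_0$. All $y$-derivatives of $\Gamma v$ are $O(Q)$ in $\|\cdot\|_+$. Hence those of $v_0$ are $O(Q)$ in $\|\cdot\|_-$, and $\|\D v_0\|_+\les Q$. So $q$ satisfies the hypotheses of Step 2. Moreover $(\D+Z+\chi^2)v=\chi^2v+h$, and this operator is smoothing, so
\begin{equation}\label{eq:Q}
Q\les\|q\|+\|h\|_+ .
\end{equation}
The constants in this paragraph do not depend on $J$ or $k$.

Let $q_j=e^{-i\pi jy_1/R}q$. Parseval's identity on $[-R,R]$ and the bound on $\partial_{y_1}q$ give
$$
\sum_{|j|\le J}\|\bar q_j\|^2\ge2R\|q\|^2-CJ^{-2}Q^2 .
$$
By \eqref{eq:Q}, we can fix $J$ so that the right side is at least $cQ^2-C\|h\|_+^2$ with $c>0$. From now on constants may depend on $J$.

The function $Wv_0$ is the sum of the terms $E_{k_j}q_j$, centered at $k_j$, and of similar terms centered at $-k_j$. In $\re\la Wv_0,\G(Wv_0)\ra$, the cross terms are $O(k^{-\infty})Q^2$ by Step 1. The diagonal terms at $-k_j$ are nonnegative, and those at $k_j$ are given by \eqref{eq:golden}. Restoring $\G h$, we obtain for large $k$
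\begin{equation}\label{eq:coercive}
\re\la Wv,\G(Wv)\ra\ge\frac ckQ^2-C\|h\|_+\big(Q+\|h\|_+\big).
\end{equation}

It remains to bound the errors. Clearly $\|z\|_-\les\mu Q$. By Step 1, $\|\Gamma\G(Wv_0)\|_+=O(k^{-\infty})Q\les\mu^2Q$. Therefore
$$
\|\Gamma z\|_+\les\mu^3Q+\mu\|h\|_+,\qquad\|h\|_+\les\|f\|_++\|\Gamma z\|_++\mu^2Q .
$$
For small $\mu$ these imply $\|h\|_+\les\|f\|_++\mu^2Q$ and $\|\Gamma z\|_+\les\|f\|_++\mu^3Q$. Inserting them in \eqref{eq:basic} and \eqref{eq:coercive} gives
$$
\frac{c\mu^2}{k}Q^2\le C\mu^3Q^2+C\|f\|_+\big(Q+\|f\|_+\big).
$$
Since $\mu\le k^{-2}$, the first term on the right is absorbed once $k$ is large. Hence $\|u\|_-\les Q\le C_k\|f\|_+$. This proves the Claim and the proposition.
\end{proof}

\begin{remark}
The proof of Proposition~\ref{prop:drive} does not use the periodicity of $V$. It applies to potentials with arbitrary time dependence, provided their spatial supports and spatial derivatives are bounded uniformly in $t$. Such a system also acquires unitary wave operators after an arbitrarily small periodic perturbation.
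\end{remark}

\begin{thebibliography}{AHS}
\bibitem[AHS]{AHS} S. Agmon, I. Herbst, E. Skibsted, \emph{Perturbation of embedded eigenvalues in the generalized $N$-body problem}, Comm. Math. Phys. 122 (1989).
\bibitem[Be]{Bec} M. Beceanu, \emph{New estimates for a time-dependent Schr\"odinger equation}, Duke Math. J. 159 (2011).
\bibitem[BG]{BG} M. Beceanu, M. Goldberg, \emph{Spectral multipliers and wave propagation for Hamiltonians with a scalar potential}, arXiv preprint, July 2022.
\bibitem[Gr]{Gr} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).
\bibitem[Gro]{Gro} K. Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, 2001.
\bibitem[Hon]{Hong} Y. Hong, \emph{Strichartz estimates for $N$-body Schr\"odinger operators with small potential interactions}, Discrete Contin. Dyn. Syst. 37 (2017).
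\bibitem[How]{Ho} J. S. Howland, \emph{Scattering theory for Hamiltonians periodic in time}, Indiana Univ. Math. J. 28 (1979).
\bibitem[IO]{IO} R. J. Iorio, M. O'Carroll, \emph{Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials}, Comm. Math. Phys. 27 (1972).
\bibitem[JK]{JK} A. Jensen, T. Kato, \emph{Spectral properties of Schr\"odinger operators and time-decay of the wave functions}, Duke Math. J. 46 (1979).
\bibitem[JSS]{JSS} J.-L. Journ\'e, A. Soffer, C. D. Sogge, \emph{Decay estimates for Schr\"odinger operators}, Comm. Pure Appl. Math. 44 (1991).
\bibitem[Ko]{Ko} E. L. Korotyaev, \emph{Scattering theory for a three-particle system with two-body interactions periodic in time}, Theoret. Math. Phys. 62 (1985).
\bibitem[MS]{MS} J. S. M{\o}ller, E. Skibsted, \emph{Spectral theory of time-periodic many-body systems}, Adv. Math. 188 (2004).
\bibitem[Na]{Na} S. Nakamura, \emph{Asymptotic completeness for three-body Schr\"odinger equations with time-periodic potentials}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 33 (1986).
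\bibitem[RS]{RS} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics IV}, Academic Press, 1978.
\bibitem[RSc]{RSch} I. Rodnianski, W. Schlag, \emph{Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. 155 (2004).
\bibitem[SS]{SS} I. M. Sigal, A. Soffer, \emph{The $N$-particle scattering problem: asymptotic completeness for short-range systems}, Ann. of Math. 126 (1987).
\bibitem[Sk]{Sk} E. Skibsted, \emph{Finite energy subspace for time-periodic Schr\"odinger operators}, arXiv:2602.05719.
\bibitem[SW]{SW} A. Soffer, M. I. Weinstein, \emph{Nonautonomous Hamiltonians}, J. Stat. Phys. 93 (1998).
\bibitem[vW]{vW} C. van Winter, \emph{Theory of finite systems of particles I}, Mat.-Fys. Skr. Danske Vid. Selsk. 2 (1964).
\bibitem[We]{We} S. Weinberg, \emph{Systematic solution of multiparticle scattering problems}, Phys. Rev. 133 (1964).
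\bibitem[Y1]{Ya1} K. Yajima, \emph{Scattering theory for Schr\"odinger equations with potentials periodic in time}, J. Math. Soc. Japan 29 (1977).
\bibitem[Y2]{Ya2} K. Yajima, \emph{Resonances for the AC-Stark effect}, Comm. Math. Phys. 87 (1982).
\end{thebibliography}

\end{document}
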